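\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{coro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RZ}{\operatorname{RZ}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
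\newcommand{\bQ}{\mathbf Q}
\newcommand{\fm}{\mathfrak m}

\title[Rigidity and flexibility of spaces of valuations]{Rigidity and flexibility of spaces of valuations in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Riemann--Zariski space, normalized non-Archimedean link, completed local ring, dual complex}
\subjclass[2020]{14B05, 14E15, 14G22}

\begin{document}

\begin{abstract}
Let $x$ be a normal closed point of a variety $X$ of dimension at least three over an algebraically closed field of characteristic zero. We prove that the homeomorphism type of the space $\RZ(X,x)$ of valuations centered at $x$ determines the completed local ring at $x$, and is determined by it. For surfaces, de Felipe showed that this space and the normalized non-Archimedean link $\NL(X,x)$ both retain only the core of the dual graph. We show that over a countable field the link of an isolated singularity depends, in every dimension, only on the dual complex up to collapses, and we classify these links in dimension three. Thus the two spaces behave differently from dimension three on.
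\end{abstract}

\maketitle

\section{Introduction}

In this paper $X$ is an algebraic variety of dimension $d$ over an algebraically closed field $k$ of characteristic zero, and $x$ is a closed point of $X$. Two spaces of valuations are attached to $(X,x)$. The Riemann--Zariski space $\RZ(X,x)$ is the set of valuation rings of $k(X)$ that dominate $\cO_{X,x}$, with the Zariski topology. The normalized non-Archimedean link $\NL(X,x)$ is the set of semivaluations $\nu:\cO_{X,x}\to[0,+\infty]$ with $\nu(\fm_x)=1$, with the topology of pointwise convergence. We ask how much of the singularity each of them remembers as a bare topological space.

De Felipe answered this question in two cases, over a fixed base field of any characteristic \cite[Theorems A and B]{dF}. At a regular point, both homeomorphism types depend only on $d$. At a normal surface singularity, both carry exactly the same information as the homeomorphism type of the core of the dual graph of a resolution. For instance, neither distinguishes a rational surface singularity from a regular point. We know of no earlier classification for singular points in higher dimension; see also the introduction of \cite{FFR}. What is known there is that the link of an isolated singularity has the homotopy type of the dual complex \cite{Th}, and that the link of a normal point, together with its sheaf of bounded analytic functions, determines $\widehat\cO_{X,x}$ \cite[Corollary 4.14]{Fa}.

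We treat first the Riemann--Zariski space. Our main result classifies it in all the remaining dimensions.

\begin{thmA}
Let $x\in X$ and $y\in Y$ be normal closed points of varieties over algebraically closed fields $k$ and $k'$ of characteristic zero, with $\dim X\geq3$. The following are equivalent:
\begin{enumerate}[(1)]
\item $\RZ(X,x)$ is homeomorphic to $\RZ(Y,y)$.
\item The completions $\widehat\cO_{X,x}$ and $\widehat\cO_{Y,y}$ are isomorphic as rings.
\item The henselizations of $\cO_{X,x}$ and $\cO_{Y,y}$ are isomorphic as rings.
\end{enumerate}
Moreover, for every homeomorphism $\varphi:\RZ(X,x)\to\RZ(Y,y)$ there is an isomorphism $\Theta:\widehat\cO_{X,x}\to\widehat\cO_{Y,y}$ such that $\varphi(\nu)\circ\Theta=\nu$ for all divisorial $\nu\in\RZ(X,x)$.
\end{thmA}

The singularities need not be isolated and the fields may be countable. In particular, for $d\geq3$ a normal point $x$ is regular if and only if $\RZ(X,x)$ is homeomorphic to $\RZ(\bA^d_k,0)$. Normality is not a real restriction. In general the connected components of $\RZ(X,x)$ are the spaces attached to the points above $x$ in the normalization, so the complete invariant is the normalization of $\widehat\cO_{X,x}$.

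The proof goes as follows. A homeomorphism induces isomorphisms between the residue fields of divisorial valuations, and hence morphisms between the reduced fibers of suitable resolutions. An inequality between intersection numbers shows that it commutes with blowing-ups along smooth centers of codimension two. It therefore acts on formal arcs, and near each arc it preserves parallel hyperplanes to a high order. This gives a ring isomorphism for each arc. These isomorphisms are glued by a Lefschetz argument.

Theorem A is a local counterpart of the reconstruction of varieties from their Zariski topology, due to Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} and extended by Castle and O'Gorman \cite{CO}. The use of pencils and of the fundamental theorem of projective geometry in such problems comes from \cite{BT,KLOS}, and we follow \cite{CO} in using definability.

We turn next to the link. Put $n=d-1$. Two compact polyhedra are \emph{$n$-equivalent} if some compact polyhedron of dimension at most $n$ collapses onto a piecewise linear (PL) copy of each. The \emph{$n$-core} of a polyhedron of dimension at most $n$ is the largest union of $n$-simplices in which no $(n-1)$-simplex is a face of exactly one $n$-simplex. For $n=1$ these are the equivalence and the core of graphs used in \cite{dF}. Below, regular points count as isolated singularities.

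\begin{thmB}
Let $(X,x)$ and $(Y,y)$ be normal isolated singularities of dimension $d\geq2$ over countable algebraically closed fields of characteristic zero. Let $\Delta_X$ and $\Delta_Y$ be the dual complexes of good resolutions. Consider the statements:
\begin{enumerate}[(1)]
\item $\Delta_X$ and $\Delta_Y$ are $(d-1)$-equivalent.
\item $\NL(X,x)$ is homeomorphic to $\NL(Y,y)$.
\item $\Delta_X$ and $\Delta_Y$ have homeomorphic $(d-1)$-cores and equal Euler characteristics.
\end{enumerate}
Then $(1)\Rightarrow(2)\Rightarrow(3)$. If $d\leq3$, the three statements are equivalent.
\end{thmB}

The case $d=2$ is contained in \cite{dF}; there the link of a regular point is the Wa\.zewski universal dendrite \cite{HLP}. Our proof is an approximate back-and-forth between inverse sequences, a method that goes back to \cite{Mi} and underlies the construction of Fra\"iss\'e limits in \cite{KK}.

The two theorems decide whether de Felipe's equivalence between the two spaces extends beyond surfaces.

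\begin{coro}[Example~\ref{cones}]
For normal points in any dimension $d\geq3$, homeomorphic Riemann--Zariski spaces imply homeomorphic links. The converse fails: over $\overline\bQ$ there are infinitely many such points with homeomorphic links and pairwise non-homeomorphic Riemann--Zariski spaces.
\end{coro}

We do not treat positive characteristic. We also leave open the classification of links over uncountable fields when $d\geq3$, and the implication $(2)\Rightarrow(1)$ of Theorem B when $d\geq4$.

The paper is organized as follows. Section~\ref{spaces} shows that a homeomorphism of Riemann--Zariski spaces is algebraic on the fibers of resolutions, and Section~\ref{charts} studies its behavior under blowing-ups. Theorem A is proved in Section~\ref{rz}. Section~\ref{poly} contains the polyhedral tools needed for Theorem B, which is proved in Section~\ref{nl}. These last two sections are independent of the previous ones, except for the final example.

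\section{Spaces of valuations}\label{spaces}

\subsection{Models}

We shrink $X$ so that it is affine and normal, and we write $n=d-1$. Until the end of Section~\ref{rz} we assume $n\geq2$.

A \emph{model} is a projective birational morphism $X'\to X$ such that $X'$ is smooth and the reduced fiber $F_{X'}$ over $x$ is a simple normal crossings divisor. We write $c_{X'}:\RZ(X,x)\to F_{X'}$ for the center map, and $Z_S=c_{X'}^{-1}(S)$ for a point or subset $S$ of $F_{X'}$. We use the following standard consequences of resolution of singularities, of Zariski's connectedness theorem and of the homeomorphism $\RZ(X,x)\simeq\varprojlim F_{X'}$.

\begin{enumerate}[$\bullet$]
\item The map $c_{X'}$ is continuous, closed and surjective, with connected fibers. The fiber $F_{X'}$ is connected.
\item Every quasi-compact open subset is of the form $Z_U$, with $U$ open in some $F_{X'}$. Hence a non-empty constructible subset contains $Z_p$ for a closed point $p$ of some model, and so contains the closure of a divisorial valuation.
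\item The closure of $\nu$ is the Riemann--Zariski space $\RZ(k_\nu|k)$ of its residue field, whose Krull dimension is $\operatorname{tr.deg}_kk_\nu$. So the closed points are the valuations with residue field $k$, and the divisorial valuations are the points whose closure has the maximal dimension $n$.
\end{enumerate}

The first two facts also hold for the space $\RZ(L|k)$ of a function field and its smooth projective models. A rational function $f$ has a value $f(v)\in\bP^1(k)$ at each closed point $v$.

We write $\nu_E$ for the valuation of a prime divisor $E$. The \emph{dimension} of a point of $F_{X'}$ is that of its closure. If $\xi\in F_{X'}$ has dimension $n-1$, then $\cO_{X',\xi}$ is regular of dimension two, and $\ord_\xi$ denotes its order valuation. If we blow up an open subset of a model along a smooth center having normal crossings with the fiber, the result is again an open subset of a model.

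\subsection{The Riemann--Zariski space of a function field}

The next proposition is a birational variant of the results of \cite{KLOS,CO}. We include a proof because we need it over countable fields too. It uses two theorems.

\begin{enumerate}[$\bullet$]
\item Given infinitely many pairwise disjoint prime divisors on a smooth projective variety, there is a morphism with connected fibers onto a smooth curve which contracts each of them, and all but finitely many of them are fibers \cite[Theorem 1.1]{BPS}.
\item An infinite field which is definable over an algebraically closed field $k'$ is definably isomorphic to $k'$ \cite[Theorem 4.15]{Po}. Here a set is \emph{definable} if it is a constructible set of $k'$-points of a variety, and a map is definable if its graph is.
\end{enumerate}

\begin{proposition}\label{global}
Let $L|k$ and $L'|k'$ be function fields of transcendence degree at least two over algebraically closed fields of characteristic zero. Let $\psi:\RZ(L|k)\to\RZ(L'|k')$ be a homeomorphism. There is a field isomorphism $\sigma:L\to L'$ with $\sigma(k)=k'$ such that
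\begin{equation}\label{values}
\sigma(f)(\psi(v))=\sigma(f(v))
\end{equation}
for all $f\in L$ and all closed points $v$.
\end{proposition}

\begin{proof}
Call \emph{pencil} of $L$ a smooth projective curve $B$ whose function field is an algebraically closed $k$-subfield of $L$, in the relative sense. It comes with a closed continuous map $\beta:\RZ(L|k)\to B$ with connected fibers.

\textit{Step 1: pencils correspond to pencils.} Choose a smooth projective model $V'$ of $L'$ such that $\psi(\beta^{-1}(b))$ is the preimage of a closed subset of $V'$ for two values $b\in B(k)$. For every $b\in B(k)$ let $D_b\subset V'$ be the image of $\psi(\beta^{-1}(b))$. It is closed and connected.

If a closed connected set $W\subset V'$ misses some $D_b$, then $\beta\circ\psi^{-1}$ maps its preimage onto a proper closed connected subset of $B$, that is, to a point. This applies to every closed point of $V'$, so the $D_b$ partition $V'(k')$. It also shows that any such $W$ lies in a single member of the partition.

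Each $D_b$ contains a divisor. Otherwise any two closed points outside $D_b$ would lie on a connected complete curve avoiding $D_b$, and the partition would have two members. By \cite{BPS} we get a pencil $\beta':V'\to B'$ such that all but finitely many $D_b$ contain a fiber. So each $D_b$ misses a fiber, and therefore lies in a fiber. Then each fiber misses some $D_b$, and therefore lies in one of them. Thus the $D_b$ are the fibers of $\beta'$, and $\psi$ induces a bijection $B(k)\to B'(k')$. We call $B'$ the partner of $B$. The same construction applies to $\psi^{-1}$.

Choose pencils $B_1,\dots,B_m$ whose fields generate $L$ and whose partners' fields generate $L'$. From now on let $V\subset\prod B_i$ and $V'\subset\prod B_i'$ be the images of the two Riemann--Zariski spaces. They are projective models, and $\psi$ induces a bijection $\psi_0:V(k)\to V'(k')$. This is a homeomorphism, because center maps are closed.

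\textit{Step 2: definability.} By Bertini's theorem there is a transcendental $t\in L$ with $k(t)$ algebraically closed in $L$. The partner of this pencil identifies the set $k$ with a cofinite subset of a curve over $k'$. In this way we regard $k$ as a definable set. Call $f\in L$ \emph{definable} if $f\circ\psi_0^{-1}$ is a definable map from a dense open subset of $V'$ to $k$. Thus $t$ is definable.

Let $f$ be algebraically independent of $t$, and let $\beta:V\dashrightarrow B$ be the pencil whose field contains $f$. Take a dense open $U\subset V$ on which $f,t,\beta$ are regular, and such that the partners of $\beta$ and $t$ are regular on $U'=\psi_0(U)$. The map $(\beta,t)$ is dominant. So, for all but finitely many $c\in k$, the closed set $N_c=\{t=f+c\}\subset U$ meets all but finitely many fibers of $\beta$. If $a\in U'$ and $a_1\in\psi_0(N_c)$ satisfy $\beta'(a)=\beta'(a_1)$, then
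\[(f+c)(\psi_0^{-1}a)=t(\psi_0^{-1}a_1).\]
The set $\psi_0(N_c)$ is closed in $U'$, and $f$ is constant on each of the remaining fibers. Hence $f+c$ is definable. Comparing two values of $c$ shows that every translation of $k$ is definable. Therefore $f$ is definable.

Comparing $f$ with its multiples shows that homotheties are definable. The functions $t$, $f$, $t+f$ and $tf$ are definable, so addition and multiplication are definable on a set containing a dense open subset of $k^2$. Finitely many translates of this set cover $k^2$, and finitely many of its images under pairs of homotheties cover $(k^*)^2$. So $(k,+,\cdot)$ is a definable field, and there is a definable isomorphism $\sigma:k\to k'$.

Every $f\in L$ is a difference of two elements independent of $t$, hence is definable. In characteristic zero the definable function $\sigma\circ f\circ\psi_0^{-1}$ agrees on a dense open set with a rational function $\sigma(f)$. This defines a field embedding $\sigma:L\to L'$. It is onto because $\psi_0^{-1}$ is injective.

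\textit{Step 3: proof of \eqref{values}.} The image by $\sigma$ of a pencil $B$ has the same fibers as its partner on a dense open set. So the two coincide, and the bijection of Step 1 agrees with $\sigma$ outside a finite set. Hence, for non-constant $f$, \eqref{values} holds whenever $f(v)$ is outside a finite set $S_f$.

Suppose that \eqref{values} fails for some $f$ and $v$. After a M\"obius transformation, $f(v)=0$ and $\sigma(f)(\psi(v))=1$. These conditions define a non-empty constructible set, so they hold on the closure of a divisorial valuation $\mu$. Take $g\in L$ with non-constant residue in $k_\mu$, and a closed specialization $w$ of $\mu$ with $g(w)\notin S_g\cup S_{g+f}\cup\{\infty\}$. Then $\sigma(g)$ and $\sigma(g+f)$ have the same finite value at $\psi(w)$, whereas their difference has value $1$. This is a contradiction.
\end{proof}

\subsection{The morphisms induced by a homeomorphism}

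We now fix a homeomorphism $\varphi:\RZ(X,x)\to\RZ(Y,y)$ as in Theorem A. Then $\dim Y=d$, and $\varphi$ preserves divisorial valuations. For each divisorial $\nu$, Proposition~\ref{global} gives an isomorphism $\sigma_\nu:k_\nu\to k_{\varphi(\nu)}$. Everything we prove for $\varphi$ also holds for $\varphi^{-1}$.

\begin{proposition}\label{transport}
All the $\sigma_\nu$ restrict to the same isomorphism $k\to k'$, by which we identify $k$ with $k'$. For every model $X'$ there are a model $Y'$ and a $k$-morphism $\rho:F_{Y'}\to F_{X'}$ such that $\rho\circ c_{Y'}\circ\varphi=c_{X'}$.
\end{proposition}

\begin{proof}
Cover $F_{X'}$ by finitely many affine open sets $U_i$. Choose $Y'$ such that $\varphi(Z_{U_i})=Z_{U_i'}$ for open sets $U_i'\subset F_{Y'}$, and such that $\varphi(\nu_E)$ is the valuation of a component of $F_{Y'}$ for each component $E$ of $F_{X'}$. For a closed point $q\in U_i'$, the set $c_{X'}(\varphi^{-1}(Z_q))$ is complete, connected and contained in $U_i$. So it is a closed point $\rho(q)$.

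Let $E'$ be a component of $F_{Y'}$, put $\nu=\varphi^{-1}(\nu_{E'})$ and write $\sigma_{E'}=\sigma_\nu$. Let $f\in\cO(U_i)$. If $E'$ meets $U_i'$, then $f$ has a residue $\bar f\in k_\nu$. By \eqref{values}, $\sigma_{E'}(\bar f)$ has no pole on $E'\cap U_i'$, and its value at $q$ is $\sigma_{E'}(f(\rho(q)))$. So $\sigma_{E'}\circ f\circ\rho$ is regular on $E'\cap U_i'$.

Suppose that $\rho(E'\cap E'')$ is infinite for two components $E',E''$. Then some $f\circ\rho$ takes infinitely many values on $E'\cap E''$. So the graph of the automorphism $\sigma_{E''}\sigma_{E'}^{-1}$ of $k'$ contains an infinite constructible set. This automorphism therefore agrees with a rational function outside a finite set. Since it fixes $\bQ$, it is the identity.

Now let $E_1,E_2$ be components of $F_{X'}$ which meet. As $n\geq2$, their intersection is infinite. For a closed point $p$ in it, the set $\rho^{-1}(p)$ is connected, because $Z_p$ is, and it meets the components corresponding to $E_1$ and $E_2$. For all but finitely many $p$, it avoids every intersection $E'\cap E''$ for which $\sigma_{E'}$ and $\sigma_{E''}$ differ on $k$. So $\sigma_{\nu_{E_1}}=\sigma_{\nu_{E_2}}$ on $k$. The first assertion follows, since $F_{X'}$ is connected and $X'$ is arbitrary.

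After the identification, $f\circ\rho$ is regular on each component of $U_i'$. It is then regular on $U_i'$, which has normal crossings. So $\rho$ is a morphism. The preimages of a closed set by $\rho\circ c_{Y'}\circ\varphi$ and by $c_{X'}$ are constructible and have the same closed points, so they are equal.
\end{proof}

\begin{definition}
Two points $\xi\in F_{X'}$ and $\eta\in F_{Y'}$ \emph{match} if $\varphi(Z_\xi)=Z_\eta$. A \emph{chart} is a pair of open sets $U\subset F_{X'}$ and $U'\subset F_{Y'}$, with a $k$-isomorphism $U\to U'$ that sends each point to a matching point.
\end{definition}

\begin{lemma}\label{open}
If $Z_\eta\subset\varphi(Z_\xi)$, there is a morphism $\rho$ from a neighborhood $U'$ of $\eta$ in $F_{Y'}$ to $F_{X'}$ such that $\rho\circ c_{Y'}=c_{X'}\circ\varphi^{-1}$ on $Z_{U'}$. If $\xi$ and $\eta$ match, they belong to a chart.
\end{lemma}

\begin{proof}
Take a model $Y''$ over $Y'$ with a morphism $F_{Y''}\to F_{X'}$ as in Proposition~\ref{transport}. Let $\Gamma$ be the reduced image of $F_{Y''}$ in $F_{X'}\times F_{Y'}$. The projection $\Gamma\to F_{Y'}$ is proper and surjective, with connected fibers. Its fiber over $\eta$ maps to the single point $\xi$, so it misses an ample divisor and is finite. Hence the projection is finite and bijective over a neighborhood of $\eta$. It is an isomorphism there, since $F_{Y'}$ is seminormal and the characteristic is zero. This gives $\rho$. If the points match, the same argument for $\varphi^{-1}$ gives a local inverse.
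\end{proof}

\section{Charts and blowing-ups}\label{charts}

\subsection{Indeterminacy}

Call a map $h:\RZ(X,x)\to\bP^N$ \emph{algebraic} if it is the composition of a center map $c_{X''}$ with a morphism $F_{X''}\to\bP^N$. Rational functions $f_0,\dots,f_N$, not all zero, define an algebraic map $(f_0:\dots:f_N)$. By Proposition~\ref{transport}, $\varphi$ transports algebraic maps to algebraic maps.

An algebraic map induces a rational map $h_E:E\dashrightarrow\bP^N$ on each component $E$ of the fiber of any model. We also write $h_\nu$ for it, where $\nu=\nu_E$. When $N=n$, its degree is taken to be zero if it is not dominant.

Given a model $X'$, let $B(h)$ be the set of closed points $p\in F_{X'}$ such that $h$ is not constant on $Z_p$. By Zariski's main theorem, $h_E$ is regular outside $B(h)$.

\begin{lemma}\label{mass}
The set $B(h)$ is closed in $F_{X'}(k)$. Let $p\in B(h)$ and let $E$ be a component of $F_{X'}$ through $p$.
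\begin{enumerate}[(a)]
\item If $B(h)\cap E$ has codimension at least two in $E$ at $p$, then $h_E$ is not regular at $p$.
\item Suppose that $N=n$, that $p$ is isolated in $B(h)$, and that $h_E$ is given near $p$ by generators of an $\fm_p$-primary ideal of $\cO_{E,p}$ of multiplicity $e$. Then $\deg h_\nu\leq e$ for every divisorial $\nu\in Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model $\pi:X''\to X'$, composed of blowing-ups with smooth centers, on whose fiber $h$ is a morphism. In case (b) we also require that $\nu$ be the valuation of a component of $F_{X''}$. Put $\mathcal L=h^*\cO(1)$. This line bundle lives only on $F_{X''}$, and we first replace it by a divisor on $X''$.

Replacing $X$ by an \'etale neighborhood of $x$ does not change the fibers. So we may assume that each center is connected and meets the fiber in a connected set. For each blowing-up $X_{i+1}\to X_i$, the Leray spectral sequence then shows that $H^2(F_{X_{i+1}},\bQ_\ell(1))$ is spanned by $H^2(F_{X_i},\bQ_\ell(1))$ and the class of the exceptional divisor. Hence the linear equations
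\[-G\cdot C=\deg\mathcal L|_C\qquad\text{for all curves $C\subset F_{X''}$ contracted by $\pi$}\]
are solved by a $\pi$-exceptional divisor $G$ with coefficients in $\bQ_\ell$. They are therefore solved by one with coefficients in $\bQ$.

We recall the negativity lemma \cite[Lemma 3.39]{KM}, for a projective birational morphism of smooth varieties. If $G$ is exceptional and $-G$ is nef on a fiber, then $G$ is effective near that fiber, and the fiber is either contained in $\Supp G$ or disjoint from it. (To get this local form, add to $-G$ a small relatively ample exceptional divisor and use the openness of ampleness.) In particular $G$ vanishes near any fiber on which it is numerically trivial. It follows that $G\geq0$ near $F_{X''}$ and that $\Supp G\cap F_{X''}=\pi^{-1}(B(h))$ on closed points. So $B(h)$ is closed. Let $\widetilde E$ be the strict transform of $E$.

(a) Near $p$, the divisor $G|_{\widetilde E}$ is exceptional over $E$. If $h_E$ were regular at $p$, this divisor would be numerically trivial on the fiber over $p$, hence zero near it. This contradicts $\pi^{-1}(p)\subset\Supp G$.

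(b) Shrink $X'$ around $p$, so that $\Supp G\cap F_{X''}$ is the complete set $P=\pi^{-1}(p)$. For a component $W$ of $\pi^*E$, let $i(W)$ be the degree of $\mathcal L^{n-1}$ on the class $G\cdot[W]$, which is supported on $P$. We have $G\cdot[\pi^*E]=\pi^*E\cdot[G]$ by \cite[Theorem 2.4]{Fu}. On the right-hand side, a component of $G$ contained in $P$ contributes zero, since $\pi^*E$ is principal near $P$. The other components contribute effective cycles. Thus
\[\sum_W\nu_W(E)\,i(W)\geq0 .\]

By the negativity lemma, $G|_{\widetilde E}$ is the divisor of the given ideal, so $i(\widetilde E)=e$. If $W\subset P$, then $i(W)=-\mathcal L^n\cdot W=-\deg h_W$. For any other $W$ we have $1\leq\dim\pi(W)\leq n-1$, and the image of $W$ by $(\pi,h)$ is generically finite over $\pi(W)$. Its fiber over $p$ has dimension at most $n-2$, so $i(W)=0$. We conclude that $\sum_{W\subset P}\nu_W(E)\deg h_W\leq e$. This proves (b), since $\nu_W(E)\geq1$.
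\end{proof}

\subsection{Points of codimension two}

The key step is the following.

\begin{proposition}\label{key}
Let $\xi\in F_{X'}$ and $\eta\in F_{Y'}$ have dimension $n-1$. If $\varphi(\ord_\xi)\in Z_\eta\subset\varphi(Z_\xi)$, then $\xi$ and $\eta$ match.
\end{proposition}

\begin{proof}
Let $\rho$ be given by Lemma~\ref{open}, so that $\rho(\eta)=\xi$. Take a model $X''$ over $X'$ which dominates the blowing-up of $\xi$ and has a morphism $\rho_1:F_{X''}\to F_{Y'}$ induced by $\varphi$. The fibers of $\rho_1$ are connected. Consider the regular surface $S=X''\times_{X'}\Spec\cO_{X',\xi}$, and let $C_0\simeq\bP^1_{\kappa(\xi)}$ be its exceptional curve with valuation $\ord_\xi$.

The set $T=\rho_1^{-1}(\eta)$ lies in the exceptional locus of $S$ and contains the generic point of $C_0$. The extension $\kappa(\eta)|\kappa(\xi)$ is finite. Hence $T$ contains every exceptional curve whose generic point it contains. Moreover $\kappa(\eta)=\kappa(\xi)$, since $\kappa(\xi)$ is algebraically closed in the function field of $C_0$. So $T$ is a connected union of exceptional curves.

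If $T$ is the whole exceptional locus, the points match. Suppose not, and let $C_1\not\subset T$ be an exceptional curve meeting $T$. Its generic point is sent by $\rho_1$ to a strict generization of $\eta$, that is, to the generic point of a component $E'$ of $F_{Y'}$. These generic points match. So the closure of $C_1$ maps birationally to $E'$, and isomorphically over $\eta$.

\textit{Step 1: two functions.} The intersection form is negative definite. So there are a divisor $D$, with support $T$ and positive coefficients, and an integer $a>0$ such that $D\cdot C_0=-a$ and $D\cdot C=0$ for the other curves $C\subset T$. Let $\delta$ be the coefficient of $C_0$ in $D$.

Write $\fm_\xi=(u_0,u_1)$ and $\fm_\xi\cO_S=\cO_S(-M)$. All exceptional curves appear in $M$, and $C_0$ has coefficient $1$. Also $M\cdot C_0=-1$, and $M$ is orthogonal to the other exceptional curves. Computing $M\cdot D$ in two ways gives $-\delta\geq-a+D\cdot C_1$. So the order $e$ of $D|_{C_1}$ at the point over $\eta$ satisfies
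\begin{equation}\label{small}
0<e<a .
\end{equation}

The divisor $D-aM$ is orthogonal to the curves in $T$. For each exceptional curve $C\not\subset T$, take a general element of the simple complete ideal attached to $C$ \cite[Appendix 5]{ZS}. Its strict transform meets $C$ and no other exceptional curve. The exceptional parts of the divisors of these elements span the orthogonal complement of $T$ over $\bQ$. After replacing $D$ by a multiple, which preserves \eqref{small}, we thus find a rational function $w$ with divisor $D-aM$ near $T$. Then
\[g_0=wu_0^a,\qquad g_1=wu_1^a\]
generate $\cO_S(-D)$ near $T$. Since $\rho_1$ is proper, they are regular along the preimage of a neighborhood of $\eta$, and there they are constant on the fibers of $\rho_1$. Their common zeros lie over the closure $\overline\eta$.

\textit{Step 2: a map of too large a degree.} Let $q$ be a general closed point of $\overline\eta$ and put $p=\rho(q)$. Then $\rho:\overline\eta\dashrightarrow\overline\xi$ is an isomorphism at $q$. Complete $u_0,u_1$ to a regular system of parameters $u_0,u_1,z_1,\dots,z_{n-1}$ at $p$, and set
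\[h=(g_0:g_1:z_1:\dots:z_{n-1}),\qquad h'=h\circ\varphi^{-1}.\]
For a closed point $q_1\neq q$ of $F_{Y'}$ near $q$, the functions $g_i$ and $z_j$ have constant finite values on $\varphi^{-1}(Z_{q_1})$, not all zero. So $q_1\notin B(h')$. Near $q$, the map $h'_{E'}$ is given by generators of the ideal $(s^e,z_1,\dots,z_{n-1})$, where $s$ is an equation of $\overline\eta$ in $E'$. This ideal has multiplicity $e$.

Let $\nu$ be the monomial valuation at $p$ with $\nu(u_i)=1$ and $\nu(z_j)=\delta$. As $p$ is general, its center on $X''$ is the fiber over $p$ of the closure of $C_0$. Thus $\varphi(\nu)\in Z_q$. Its residue field is $k(\tau,\zeta_1,\dots,\zeta_{n-1})$, where $\tau=u_1/u_0$ and $\zeta_j=z_j/u_0^\delta$. Since $\ord_\xi(g_0)=\delta$ and $p$ is general, the residue of $g_0/u_0^\delta$ is a non-zero rational function $R(\tau)$. Hence
\[h_\nu=(R(\tau):R(\tau)\tau^a:\zeta_1:\dots:\zeta_{n-1}),\]
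which has degree $a$. By Lemma~\ref{open}, so has $h'_{\varphi(\nu)}$. Lemma~\ref{mass}(b) gives $a\leq e$, contradicting \eqref{small}.
\end{proof}

\begin{corollary}\label{factor}
For every model $Y_0$ there are a model $Y_1\to Y_0$, a model $X'$ and a closed set $\Sigma\subset F_{Y_0}$ of dimension at most $n-2$, such that every point of $F_{Y_1}$ not lying over $\Sigma$ matches a point of $F_{X'}$.
\end{corollary}

\begin{proof}
Take $X'$ with a morphism $\rho:F_{X'}\to F_{Y_0}$ induced by $\varphi$. The generic points of $F_{Y_0}$ match points of $F_{X'}$. Starting from $Y_1=Y_0$, we blow up repeatedly and keep the following property: if $\xi\in F_{X'}$ and $\rho(\xi)$ has dimension $n-1$, then $\varphi(Z_\xi)$ lies in a single $Z_\eta$ with $\eta\in F_{Y_1}$.

Let $\eta_0\in F_{Y_0}$ have dimension $n-1$. Suppose that a closed point $\eta$ of the fiber of $Y_1$ over $\eta_0$ matches no point of $F_{X'}$. The center of $\varphi^{-1}(\ord_\eta)$ on $X'$ lies in $\rho^{-1}(\eta_0)$, so it has dimension at least $n-1$. By Proposition~\ref{key} for $\varphi^{-1}$, it is the generic point of a component of $F_{X'}$.

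Blow up $\eta$, and extend the result to a model by modifications over a proper closed subset of $\overline{\eta_0}$. Let $\xi\in\rho^{-1}(\eta_0)$ have dimension $n-1$, with $\varphi(Z_\xi)\subset Z_\eta$. The set $\varphi(Z_\xi)$ is connected and closed in $Z_\eta$, and it misses $\ord_\eta$. So its image in the new exceptional curve is a point, and the property persists.

Each step uses a different component of $F_{X'}$, so the process stops. Matching is an open condition by Lemma~\ref{open}. So, at the end, all points over points of dimension at least $n-1$ are matched. We let $\Sigma$ be the image of the unmatched locus.
\end{proof}

\subsection{Blowing up a chart}

\begin{proposition}\label{blowup}
Let $(U,U')$ be a chart. Let $W\subset U$ be a smooth closed subvariety of dimension $n-1$, contained in exactly one component $E$ and transversal to the strata formed by the others. Let $W'$ be its image in $U'$. The preimages of $U$ and $U'$ in the blowing-ups of the models along $W$ and $W'$ form a chart.
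\end{proposition}

\begin{proof}
Let $P\to W$ and $P'\to W'$ be the exceptional $\bP^1$-bundles, and let $\xi,\eta$ be the generic points of $W,W'$. If $\varphi(\ord_\xi)$ were centered at a closed point $\eta_1$ of the generic fiber of $P'$, Proposition~\ref{key} would give $Z_{\eta_1}=\varphi(Z_\xi)=Z_\eta$, which is absurd. So $\varphi(\ord_\xi)=\ord_\eta$. The connectedness argument of the previous proof, used in both directions, shows that the closed points of the two generic fibers match. Hence we have a chart outside the preimage of a proper closed subset $W_0\subset W$.

We work near a closed point $p\in W$. Choose equations $E=\{t=0\}$ and $W=\{t=f=0\}$, and similarly $t',f'$ on the other side. Put $h=(t':f')\circ\varphi$. On the blowing-up, $B(h)$ lies over $W_0$. The map $h$ is constant on the strict transform $\widetilde E\simeq E$, in which $W_0$ has codimension at least two. So $B(h)\cap\widetilde E=\emptyset$ by Lemma~\ref{mass}(a). Since $B(h)$ misses the section $\widetilde E\cap P$, it is finite over $W_0$. It therefore has codimension at least two in $P$.

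Over $W\setminus W_0$ the chart identifies $P$ with $P'$ and respects the two sections. So
\[h_P=(\lambda t:\alpha f+\beta t)\]
with $\alpha,\beta,\lambda\in\cO_{W,p}$ having no common factor and $\alpha\lambda\neq0$. As $h_P$ is regular along the section $t=0$, the coefficient $\alpha$ is a unit. In other words, the slope $\alpha/\lambda$ of the affine map $f/t\mapsto f'/t'$ has a regular inverse. By symmetry the slope is itself regular, so $\lambda$ is a unit.

Thus $h_P$ is regular over $p$, and Lemma~\ref{mass}(a) shows that $B(h)$ has no point over $p$. This means that, over $p$, the center of a closed point $v$ on the first blowing-up determines the center of $\varphi(v)$ on the second. By symmetry all closed points match, and Lemma~\ref{open} completes the proof.
\end{proof}

Consider a chart with $U=\{t=0\}\subset\Spec A$ and $U'=\{t'=0\}\subset\Spec A'$, where $\Spec A$ and $\Spec A'$ are open in the models and $t,t'$ are reduced equations. Call $f\in A$ \emph{transversal} if, at each of its zeros in $U$, it forms part of a regular system of parameters together with the equations of the components of $U$ through that zero.

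For $N\geq1$ let $U(f,N)$ be the fiber $\{t=0\}$ of $\Spec A[f/t^N]$. It is the product of $U\cap\{f=0\}$ with an affine line with coordinate $f/t^N$, and
\[Z_{U(f,N)}=\{v\in Z_U: v(f)\geq N\,v(t)\}.\]
For transversal $f\in A$ and $f'\in A'$, we write $f\sim_Nf'$ if $U(f,N)$ and $U'(f',N)$ form a chart. This depends only on $f$ modulo $t^N$ and on $f'$ modulo $t'^N$.

\begin{corollary}\label{tubes}
Let $f$ and $f'$ be transversal.
\begin{enumerate}[(a)]
\item If their zeros in $U$ and $U'$ correspond, then $f\sim_1f'$.
\item If $f\sim_Nf'$, then $f\sim_{N+1}f'-ct'^N$ for some $c\in A'$.
\end{enumerate}
In particular, for every transversal $f$ and every $N$ there is an $f'$ with $f\sim_Nf'$, and conversely.
\end{corollary}

\begin{proof}
(a) Locally write $t=t_1\cdots t_r$, with one factor for each component. Blowing up $\{f=t_1=0\}$ and removing the strict transform of $\{t_1=0\}$ gives $\Spec A[f/t_1]$. We repeat this with the strict transform $\{f/t_1=t_2=0\}$ of $\{f=t_2=0\}$, and so on. The centers on the two sides correspond at each step, so Proposition~\ref{blowup} applies.

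(b) The isomorphism $U(f,N)\to U'(f',N)$ lies over $U\to U'$. So it sends the section $f/t^N=0$ to a section $f'/t'^N=c$, and $c$ lifts to $A'$. Apply (a) in this new chart to $f/t^N$ and $f'/t'^N-c$.

For the last assertion, start with any lift to $A'$ of $f|_U$.
\end{proof}

\section{Homeomorphism type of \texorpdfstring{$\RZ(X,x)$}{RZ(X,x)}}\label{rz}

\subsection{Arcs}

We keep the previous notation. Let $p$ be a smooth closed point of $U$, with image $p'\in U'$. An \emph{arc} at $p$ is a smooth formal curve $\gamma$ through $p$, transversal to $U$. Its ring is $\cO_\gamma=k[[t]]$, and we write $f(\gamma)\in\cO_\gamma$ for the restriction of a function $f$. A regular system of parameters $t,z_1,\dots,z_n$ identifies the arcs at $p$ with $(t\,k[[t]])^n$. Put
\[Z(\gamma,N)=\{v\in Z_p: v(z_i-a_i)\geq N\,v(t)\text{ for all }i\},\]
where $a_i\in k[t]$ is the truncation of $z_i(\gamma)$ modulo $t^N$. A function $f$ satisfies $\ord f(\gamma)\geq N$ if and only if $v(f)\geq N\,v(t)$ for all $v\in Z(\gamma,N)$. In particular this set does not depend on the parameters.

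Choose parameters $z_i'$ at $p'$ which lift the $z_i|_U$. Applying Corollary~\ref{tubes}(a) $n$ times shows that the fibers of $\Spec A[z_1/t,\dots,z_n/t]$ and $\Spec A'[z_1'/t',\dots,z_n'/t']$ form a chart. They are affine spaces, whose closed points are the classes of arcs modulo $t^2$ and $t'^2$. Iterating, we get a bijection $\gamma\mapsto\gamma'$ from the arcs at $p$ to the arcs at $p'$ such that $\varphi(Z(\gamma,N))=Z(\gamma',N)$ for all $N$. It preserves orders of contact between arcs. Moreover, if $f\sim_Nf'$, then
\begin{equation}\label{contact}
\ord f(\gamma)\geq N\iff\ord f'(\gamma')\geq N .
\end{equation}

We need a form of the fundamental theorem of affine geometry. A linear form over a local ring is \emph{unimodular} if one of its coefficients is a unit.

\begin{lemma}\label{affine}
Let $R,R'$ be local Artin rings, $n\geq2$, and let $\Phi:R^n\to R'^n$ be a bijection with $\Phi(0)=0$. Suppose that for each unimodular form $\ell$ there is a unimodular form $\ell'$ such that $\Phi$ maps each level set of $\ell$ onto a level set of $\ell'$. Then $\Phi$ is semilinear with respect to a ring isomorphism $\sigma:R\to R'$.
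\end{lemma}

\begin{proof}
The forms attached to the coordinates $b_1,\dots,b_n$ define an injective, hence bijective, endomorphism of $R'^n$. Taking them as coordinates, we have $\Phi(b)=(s_1(b_1),\dots,s_n(b_n))$ for bijections $s_i$.

Let $\ell=b_i-\lambda b_j$ with $i\neq j$. Then $\ell'$ vanishes on all axes except possibly the $i$-th and $j$-th, and it is injective on the $i$-th axis. So, up to a unit, $\ell'=b_i'-\beta_{ij}(\lambda)b_j'$. This gives
\[s_i(c+\lambda b)=s_i(c)+\beta_{ij}(\lambda)\,s_j(b)\qquad(b,c,\lambda\in R).\]
In particular $s_i=\beta_{ij}(1)s_j$, and $s_i(\lambda)=\beta_{ij}(\lambda)s_j(1)$. As $s_i$ is onto, $s_j(1)$ is a unit. Rescale the coordinates so that all $s_j(1)=1$. Then all the $s_i$ and $\beta_{ij}$ are one and the same map $\sigma$, and the displayed formula says that it is a ring homomorphism.
\end{proof}

\begin{proposition}\label{theta}
To each arc $\gamma$ in a chart one can attach a ring isomorphism $\theta_\gamma:\cO_\gamma\to\cO_{\gamma'}$ so that the following holds. Let $u\in\cO_{X,x}$ and $M\geq1$, and let $f'$ be transversal near a zero $q\in U'$, which need not be a smooth point of $U'$. Then there is a function $w$, regular near $q$, such that
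\[\theta_\gamma(u(\gamma))\equiv w(\gamma')\pmod{t'^M}\]
for all arcs $\gamma'$ at points near $q$ with $\ord f'(\gamma')\geq2M+2$. The isomorphisms $\theta_\gamma^{-1}$ have the same property with $X$ and $Y$ exchanged.
\end{proposition}

\begin{proof}
Fix an arc $\gamma$, and parameters $(t,z)$ and $(t',z')$ at the origins of $\gamma$ and $\gamma'$. We make this choice once for each pair of local rings. Put $R_N=\cO_\gamma/(t^N)$ and $R_N'=\cO_{\gamma'}/(t'^N)$. Since orders of contact are preserved, the formula
\[(\gamma+t^Nb)'\equiv\gamma'+t'^N\Phi_N(b)\pmod{t'^{2N}}\]
defines a bijection $\Phi_N:R_N^n\to R_N'^n$ with $\Phi_N(0)=0$.

Suppose that $f\sim_{2N}f'$ and $\ord f(\gamma)\geq2N$, so that also $\ord f'(\gamma')\geq 2N$. By Taylor's formula, $f(\gamma+t^Nb)\equiv t^N\ell(b)$ modulo $t^{2N}$ for a unimodular form $\ell$. In the same way $f'$ gives a form $\ell'$. For any regular function $u$ we have $f-t^Nu\sim_Nf'$. So, by Corollary~\ref{tubes}(b),
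\[f-t^Nu\ \sim_{2N}\ f'-t'^Nw_u\]
for a regular function $w_u$, which does not depend on $\gamma$. Now \eqref{contact} gives
\begin{equation}\label{planes}
\Phi_N(\{\ell=u(\gamma)\})=\{\ell'=w_u(\gamma')\}.
\end{equation}

Every unimodular $\ell$ arises in this way, from a function $f$ which is affine in $z$ with coefficients in $k[t]$. Every level arises from some $u\in k[t]$. So by Lemma~\ref{affine} the map $\Phi_N$ is semilinear with respect to an isomorphism $\sigma_N:R_N\to R_N'$. The relation $\Phi_N(tb)\equiv t'\Phi_{N+1}(b)$ modulo $t'^N$ shows that $\sigma_{N+1}\equiv\sigma_N$ modulo $t'^{N-1}$. We let $\theta_\gamma$ be the limit of the $\sigma_N$. The same construction for $\varphi^{-1}$ gives $\theta_\gamma^{-1}$.

Now let $u$, $M$ and $f'$ be as in the statement. Put $N=M+1$ and choose $f$ with $f\sim_{2N}f'$. The sections $f/t^N=0$ and $f/t^N=1$ of $U(f,N)$ are disjoint, hence so are their images $f'/t'^N=0$ and $f'/t'^N=w_1$. Thus $w_1$ is a unit at $q$. For each arc as in the statement, \eqref{planes} and semilinearity give
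\[w_u(\gamma')\equiv\sigma_N(u(\gamma))\,w_1(\gamma')\pmod{t'^N}.\]
(The equations $t,t'$ near $q$ differ by units from those chosen for $\gamma$. This multiplies the levels in \eqref{planes} by units independent of $u$, which cancel.) We take $w=w_u/w_1$.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ and of the last assertion]
Fix a model $Y_0$, embedded in a projective space, and write $F=F_{Y_0}$. Let $\pi:Y_1\to Y_0$, $X'$ and $\Sigma$ be given by Corollary~\ref{factor}. Let $F^\circ$ be the dense open set of smooth points of $F\setminus\Sigma$ over which $\pi$ is an isomorphism. Let $F_M$ be the subscheme of $Y_0$ defined by the divisor $MF$. It is projective and Cohen--Macaulay of dimension $n$. As $Y$ is normal, the theorem on formal functions gives $\widehat\cO_{Y,y}=\varprojlim H^0(F_M,\cO)$.

Fix $u\in\cO_{X,x}$. We shall find $\Theta(u)\in\widehat\cO_{Y,y}$ such that
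\begin{equation}\label{goal}
\Theta(u)(\gamma')=\theta_\gamma(u(\gamma))\quad\text{for all arcs $\gamma'$ at points of $F^\circ$.}
\end{equation}

\textit{Step 1: gluing along a hypersurface.} Call a hypersurface section $H$ of $Y_0$ \emph{suitable} if $H_1=\pi^*H$ has transversal local equations along $F_{Y_1}$, and $H$ contains no irreducible component of $\Sigma$ or of $F\setminus F^\circ$. A general $H$ is suitable, by Bertini's theorem. The same holds for a general $H$ of large degree among those having at least a given order of contact with a given arc at a point $q\in F^\circ$. Indeed, $q$ is the only base point of that linear system, and its general member is transversal at $q$.

Let $H$ be suitable. At each closed point of $H_1\cap F_{Y_1}$ not over $\Sigma$, apply Proposition~\ref{theta} to a local equation $f'$ of $H_1$. The class of $w$ modulo $(f',t'^M)$ is determined by its values on the arcs contained in $H_1$. So these classes glue, and they are compatible as $M$ varies. They define a formal function on the completion of $H_1$ along $F_{Y_1}$, away from $\pi^{-1}(\Sigma)$.

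We have $\pi_*\cO_{H_1}=\cO_H$, because $\pi_*\cO_{Y_1}=\cO_{Y_0}$ and $R^1\pi_*\cO_{Y_1}=0$. By the theorem on formal functions, our function descends to $H$. For each $M$ it gives a regular function on $(H\cap F_M)\setminus\Sigma$. This function extends to $H\cap F_M$, which is Cohen--Macaulay of dimension $n-1$, since $H\cap\Sigma$ is empty or has dimension at most $n-3$.

\textit{Step 2: lifting from the hypersurface.} On a projective Cohen--Macaulay scheme of pure dimension $r$, the groups $H^i(\cO(-m))$ vanish for $i<r$ and $m\gg0$ \cite[III, Theorem 7.6]{Ha}. Fix $M$. Since $n\geq2$, the restriction
\[H^0(F_M,\cO)\to H^0(H\cap F_M,\cO)\]
is bijective when $H$ has large degree. So the function of Step 1 lifts to a unique $s_H\in H^0(F_M,\cO)$.

Let $H^*$ be general of sufficiently large degree. The set $H\cap H^*\cap F^\circ$ is dense in $H\cap H^*\cap F$, and along it $H\cap H^*$ is smooth and transversal to $F$. The functions $s_H$ and $s_{H^*}$ agree on the arcs contained in $H\cap H^*$. So they agree on $H\cap H^*\cap F_M$, which has no embedded points. Restriction from $H\cap F_M$ to this subscheme is injective, by the same vanishing. Hence $s_H=s_{H^*}$. It follows that $s_H$ is a function $s_M$ independent of the suitable $H$ of large degree.

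Given an arc $\gamma'$ at $q\in F^\circ$, choose such an $H$ having contact at least $2M+2$ with $\gamma'$. Near $q$ we have $s_M\equiv w$ modulo $(f',t'^M)$. So Proposition~\ref{theta} gives $s_M(\gamma')\equiv\theta_\gamma(u(\gamma))$ modulo $t'^M$. In particular the $s_M$ are compatible, and their limit $\Theta(u)$ satisfies \eqref{goal}.

\textit{Step 3: conclusion.} For $q\in F^\circ$, the domain $\widehat\cO_{Y,y}$ injects into $\widehat\cO_{Y_0,q}$. So its elements are determined by their values on the arcs at $q$. By \eqref{goal}, $\Theta$ is then a local ring homomorphism. It extends to $\widehat\cO_{X,x}$, and \eqref{goal} persists by continuity.

The same construction for $\varphi^{-1}$, starting from the model $X'$, gives $\Theta':\widehat\cO_{Y,y}\to\widehat\cO_{X,x}$. Near a general point of a component of $F$, the two constructions use the same chart. There \eqref{goal} and its analogue for $\Theta'$ show that $\Theta'$ is the inverse of $\Theta$.

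Let $E'$ be a component of $F$. The value of $\nu_{E'}$ on a formal function is its order on any arc at a general point of $E'$. So \eqref{goal} gives $\nu_{E'}\circ\Theta=\varphi^{-1}(\nu_{E'})$. Finally, by \eqref{goal} again, $\Theta$ does not change when $Y_0$ is replaced by a model over it. So this equality holds for every divisorial valuation.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(3)$]
Let $R$ and $S$ be the two henselizations and let $\Theta:\widehat R\to\widehat S$ be a ring isomorphism. It need not preserve the subfields of constants. We identify $k$ with $k'$ by the isomorphism that $\Theta$ induces on residue fields. We use Artin's theorem \cite[Theorem 1.10]{Ar}: a solution in $\widehat S$ of a finite polynomial system over $S$ can be approximated to any order by solutions in $S$. Applied to one equation over $R$, it also shows that $R$ is algebraically closed in the domain $\widehat R$.

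Write $X=\Spec k[z]/(g)$, with $x$ the origin. Let $C\subset k$ be a finitely generated $\bQ$-algebra containing the coefficients of the equations $g$, and let $k_0$ be its fraction field. By Artin's theorem there is a homomorphism $C[z]/(g)\to S$ congruent to $\Theta$ modulo $\fm_y^2$. On $C$ it lifts the inclusion into the residue field $k$, so it extends to $k_0$. Let $\mathcal B$ be a transcendence basis of $k|k_0$. We extend the homomorphism by the identity on $\mathcal B$, and then to $k$ by Hensel's lemma.

We obtain a local homomorphism $R\to S$ which is surjective on residue fields and on cotangent spaces. The induced map on completions is then a surjection between domains of equal dimension, hence an isomorphism. The fraction fields of $R$ and $S$ have the same finite transcendence degree over $\bQ(\mathcal B)$. So $S$ is algebraic over $R$, and therefore equal to it.
\end{proof}

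\begin{proof}[Proof of $(3)\Rightarrow(1)$]
By \cite[Proposition 3.4]{dF}, $\RZ(X,x)$ is homeomorphic to the space of valuation rings of $\operatorname{Frac}R$ which dominate the henselization $R$. That space depends only on the ring $R$.
\end{proof}

\section{Polyhedral tools}\label{poly}

From now on $n=d-1\geq1$, and all polyhedra are compact of dimension at most $n$. We refer to \cite{RS} for PL topology. The relation of $n$-equivalence is transitive: if $L$ and $L'$ both collapse onto $K$, then $L\cup_KL'$ collapses onto $L$ and onto $L'$.

\subsection{Fins}

Let $\alpha:P\to K$ be a PL map with finite fibers, where $\dim P\leq n-1$, and let $\ell:P\to[0,\infty)$ be PL. We denote by $K[P,\ell]$ the polyhedron obtained by gluing the \emph{fin}
\[\{(z,s)\in P\times\mathbf R:0\leq s\leq\ell(z)\}\]
to $K$ along $(z,0)\mapsto\alpha(z)$. Its \emph{projection} $r$ onto $K$ sends $(z,s)$ to $\alpha(z)$. Shrinking $s$ gives a strong deformation retraction onto $K$ along the fibers of $r$.

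We call $r$ an \emph{elementary retraction} if $\alpha$ is the inclusion of a PL ball and $\ell$ vanishes exactly on its boundary. All pairs formed by a PL ball of a given dimension and a face of it are PL homeomorphic. So every elementary collapse is realized by an elementary retraction, up to a PL homeomorphism fixing $K$. Let $\cC$ be the class of compositions of elementary retractions and PL homeomorphisms. A map in $\cC$ is a retraction onto a PL copy of its target.

\begin{lemma}\label{fins}
Let $P_1\subset P$ be a subpolyhedron, possibly empty, and let $\ell_1$ be a PL function on $P_1$ with $0\leq\ell_1\leq\ell$. There are retractions $g:K[P,\ell]\to K[P_1,\ell_1]$ in $\cC$ with $r\circ g$ arbitrarily close to $r$.
\end{lemma}

\begin{proof}
Take a fine triangulation of $P$ for which $\alpha$ is simplicial, $P_1$ is a subcomplex, and $\ell,\ell_1$ are affine on simplices. Over each simplex, the closure of the part to be removed is empty or a convex cell. We collapse these cells from their upper faces, in order of decreasing dimension. A point lying over a closed simplex stays over it throughout. So $r\circ g$ is close to $r$.
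\end{proof}

\subsection{Dual complexes}

Let $(X,x)$ be a normal isolated singularity, with $X\setminus\{x\}$ smooth. A \emph{good resolution} is a model $X_0$ which is an isomorphism over $X\setminus\{x\}$ and on which $\fm_x$ becomes invertible. A \emph{refinement} of $X_0$ is the result of a sequence of blowing-ups along smooth connected centers, contained in the fiber and having normal crossings with it.

The dual complex $\Delta(X_0)$ has one simplex for each stratum of $F_{X_0}$. It embeds in $\NL(X,x)$ as the set of normalized monomial valuations. The coordinates $z_i$ on a simplex are the values of the equations of the components $E_i$ through the stratum. Taking these values defines a continuous retraction $r:\NL(X,x)\to\Delta(X_0)$, compatible with refinements; see \cite{JM,Th}. We also write $r$ for its restrictions.

\begin{lemma}\label{refine}
If $X_1\to X_0$ is a single blowing-up as above, then $r:\Delta(X_1)\to\Delta(X_0)$ is a PL homeomorphism or the projection of a fin. For any refinement, $r$ is thus a uniform limit of retractions in $\cC$.
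\end{lemma}

\begin{proof}
If the center $W$ is a stratum, $\Delta(X_1)$ is a stellar subdivision of $\Delta(X_0)$. Otherwise let $E_1,\dots,E_j$ be the components containing $W$, so that $\dim W\leq n-j$. Let $P$ be the join of the simplex on $E_1,\dots,E_j$ with the dual complex of the divisor cut on $W$ by the other components. Then $\dim P\leq n-1$, and $\Delta(X_1)$ is obtained by attaching the cone over $P$ to $\Delta(X_0)$.

A point with coordinate $s$ for the new divisor and coordinates $w_i$ for the others retracts to the point with $z_i=w_i+s$ for $i\leq j$ and $z_i=w_i$ otherwise. So $\Delta(X_1)=\Delta(X_0)[P,\min_{i\leq j}z_i]$. The last assertion follows from Lemma~\ref{fins} with $P_1=\emptyset$.
\end{proof}

\begin{lemma}\label{hyperplane}
Let $\tau$ be a subcomplex of $\Delta(X_0)$ of dimension at most $n-1$. There is a refinement $X_1$ with $\Delta(X_1)=\Delta(X_0)[P,\ell]$, where $\ell>0$, the projection is $r$, and a subcomplex of $P$ maps isomorphically onto $\tau$.
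\end{lemma}

\begin{proof}
Let $H$ be a general hyperplane section of $X_0$, and let $P$ be the dual complex of $H\cap F_{X_0}$. By Bertini's theorem, $H$ meets each stratum of dimension at least two in an irreducible set, each one-dimensional stratum in a non-empty finite set, and no zero-dimensional stratum. So $P$ maps onto the $(n-1)$-skeleton of $\Delta(X_0)$, isomorphically over the $(n-2)$-skeleton. Hence $\tau$ lifts to $P$.

Blow up $H\cap E_1$, then the strict transform of $H\cap E_2$, and so on for all components. These blowing-ups are toroidal for $H+F_{X_0}$, and they introduce the rays $e_i+e_H$ in the cone complex of that divisor. The cones not containing $e_H$ fill the region $0\leq z_H\leq\sum z_i$. So we may take $\ell=\sum z_i$.
\end{proof}

The next result says that refinements absorb every expansion of the dual complex.

\begin{proposition}\label{absorb}
Let $f:K\to\Delta(X_0)$ belong to $\cC$ and let $\varepsilon>0$. There are a refinement $X_1$ and a map $g:\Delta(X_1)\to K$ in $\cC$ such that $f\circ g$ is $\varepsilon$-close to $r$. The same then holds for every refinement of $X_1$.
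\end{proposition}

\begin{proof}
The last assertion follows from Lemma~\ref{refine}.

Suppose first that $f$ is the elementary retraction of $K=\Delta(X_0)[\tau,\ell_1]$. Subdivide $\Delta(X_0)$ so that $\tau$ is a subcomplex, and move each vertex slightly, inside the open simplex containing it, to a rational point. This changes $f$ by a PL homeomorphism close to the identity, so we may assume that $\tau$ is rational. Every rational subdivision is refined by a sequence of the stellar subdivisions given by blowing up strata \cite[\S2]{DP}. So we may assume that $\tau$ is a subcomplex of $\Delta(X_0)$. Take $X_1$ as in Lemma~\ref{hyperplane}. Multiplying $\ell_1$ by a small constant, we get $\ell_1\leq\ell$. Lemma~\ref{fins} then provides $g$.

In general we use induction on the number of elementary retractions. Write $f=f_1\circ e$, where $e:K=K_1\cup B\to K_1$ is the elementary retraction of a fin $B$. By induction there is $g_1:\Delta(X_1)\to K_1$ in $\cC$ with $f_1\circ g_1$ close to $r$. Attach $B$ to the copy of $K_1$ in $\Delta(X_1)$ onto which $g_1$ retracts. We get an elementary retraction $e'$ of $\Delta(X_1)\cup B$ onto $\Delta(X_1)$, and a map $g_1\cup\mathrm{id}:\Delta(X_1)\cup B\to K$ in $\cC$. They satisfy
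\[e\circ(g_1\cup\mathrm{id})=g_1\circ e'.\]
By the first case there is $g_2:\Delta(X_2)\to\Delta(X_1)\cup B$ in $\cC$ with $e'\circ g_2$ as close to $r$ as we wish. We take $g=(g_1\cup\mathrm{id})\circ g_2$.
\end{proof}

\section{Homeomorphism type of \texorpdfstring{$\NL(X,x)$}{NL(X,x)}}\label{nl}

In this section the base fields are countable. There are then countably many ideals $(f)+\fm_x^N$ with $f\in\cO_{X,x}$ and $N\geq1$. Call a sequence of successive refinements $X_i$ \emph{exhaustive} if each of these ideals becomes invertible on some $X_i$. Such sequences exist by Hironaka's theorem, and for them
\begin{equation}\label{limit}
\NL(X,x)\simeq\varprojlim\Delta(X_i).
\end{equation}
Indeed, if $(f)+\fm_x^N$ is invertible on $X_i$, then $\min\{\nu(f),N\}$ depends only on the image of $\nu$ in $\Delta(X_i)$. So the natural continuous map is injective. It has dense image, and $\NL(X,x)$ is compact.

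We now prove Theorem B, writing $\Delta_X=\Delta(X_0)$ and $\Delta_Y=\Delta(Y_0)$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
There is a polyhedron with maps in $\cC$ to both $\Delta(X_0)$ and $\Delta(Y_0)$. Applying Proposition~\ref{absorb} to the first map and composing with the second, we get $a_0:\Delta(X_1)\to\Delta(Y_0)$ in $\cC$. We then apply Proposition~\ref{absorb} alternately on the two sides. This gives refinements $X_i$ and $Y_i$, and maps
\[b_i:\Delta(Y_i)\to\Delta(X_i),\qquad a_i:\Delta(X_{i+1})\to\Delta(Y_i)\qquad(i\geq1)\]
in $\cC$, such that $a_{i-1}\circ b_i$ and $b_i\circ a_i$ are close to the retractions $r$.

By the last assertion of that proposition, we can make both sequences exhaustive. At the $m$-th step we take the error so small that it stays below $2^{-m}$ after applying any of the finitely many compositions of the maps $r,a_i,b_i$ constructed before.

For points $u=(u_i)$ and $v=(v_i)$ of the two inverse limits, put
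\[a(u)_j=\lim_{i\to\infty}r(a_i(u_{i+1}))\in\Delta(Y_j),\qquad b(v)_j=\lim_{i\to\infty}r(b_i(v_i))\in\Delta(X_j).\]
The terms of index $i-1$ and $i$ of the first sequence are both close to $r(a_{i-1}b_ia_i(u_{i+1}))$, with summable errors. So this sequence converges uniformly, and likewise the second. Thus $a$ and $b$ are continuous maps between the inverse limits. By the choice of the errors, the distance from $r(b_i(a(u)_i))$ to $r(b_ia_i(u_{i+1}))$ tends to zero, and the latter point tends to $u_j$. So $b\circ a$ is the identity, and similarly $a\circ b$. We conclude by \eqref{limit}.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(3)$]
Let $\varphi$ be a homeomorphism from $\NL(X,x)$ to $\mathcal N=\NL(Y,y)$, and take an exhaustive sequence $Y_j$ starting from $Y_0$. We use \v Cech cohomology, which commutes with inverse limits of compact pairs. By Lemma~\ref{refine}, for $l\geq j$ the complex $\Delta(Y_l)$ deformation retracts onto $\Delta(Y_j)$ along the fibers of $r$. So $\mathcal N$ has the cohomology of $\Delta_Y$, and the two Euler characteristics are equal. For the same reason, if $S\subset\Delta(Y_j)$ is closed and $A=\Delta(Y_j)\cup r^{-1}(S)\subset\mathcal N$, then $H^*(\mathcal N,A)=0$.

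Let $\sigma$ be an $n$-simplex of $\Delta_X$. We claim that $\varphi(\sigma)$ lies in some $\Delta(Y_j)$. By Lemma~\ref{hyperplane} applied to $\partial\sigma$, the link $\NL(X,x)$ contains $\sigma\cup(\partial\sigma\times[0,\varepsilon])$. So $\varphi(\sigma)$ lies in the interior of a closed $n$-disc $D\subset\mathcal N$. For large $j$, the images of $\varphi(\sigma)$ and $\partial D$ in $\Delta(Y_j)$ are disjoint. Take $S=r(\partial D)$ and $A$ as above. The covering dimension of $\mathcal N$ is at most $n$ by \eqref{limit}. Hence the map
\[0=H^n(\mathcal N,A)\longrightarrow H^n(D\cup A,A)=H^n_c(D\setminus A)\]
is onto. As $D\setminus A$ is open in the interior of $D$, it must be empty. This proves the claim.

So the image $Q$ of the $n$-core of $\Delta_X$ lies in some $\Delta(Y_j)$. Let $Q_0\subset Q$ be the image of the $(n-2)$-skeleton of that core. Each point of $Q\setminus Q_0$ is interior to an $n$-disc contained in $Q$. Suppose that $Q$ meets an open $n$-simplex $s$ of $\Delta(Y_j)$. By invariance of domain, $(Q\setminus Q_0)\cap s$ is a non-empty open and closed subset of the connected set $s\setminus Q_0$. So $s\subset Q$. Since $Q$ has pure dimension $n$, it is a union of $n$-simplices. It has no free $(n-1)$-face, again by invariance of domain.

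Thus $Q$ lies in the $n$-core of $\Delta(Y_j)$. This is the $n$-core of $\Delta_Y$, because collapses do not change it. By symmetry, $\varphi$ maps one core onto the other.
\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ for $d\leq3$]
The dual complexes are connected. For $d=2$, a connected graph collapses onto its core, or onto a point if the core is empty, and the result follows.

Let $d=3$. A connected polyhedron of dimension at most two collapses onto the union of its $2$-core and a graph. Sliding one end of an edge of this graph along another edge of the polyhedron is a $2$-equivalence: after subdividing, we attach a triangle along the two edges and collapse it from the old edge. By such slides and by collapsing free edges, we reach the following form. It consists of a base point, one arc joining it to a prescribed point of each component of the core, and some loops at the base point. The number of loops is determined by the core and the Euler characteristic. Homeomorphic polyhedra of dimension two are PL homeomorphic \cite{Pa}. So $\Delta_X$ and $\Delta_Y$ are $2$-equivalent.
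\end{proof}

We end by comparing the two spaces, which proves the corollary stated in the introduction.

\begin{example}\label{cones}
By \cite[Proposition 3.1]{dF}, the link of a normal point is the space of normalized semivaluations of $\widehat\cO_{X,x}$. A non-negative semivaluation vanishes on all units, so this space depends only on the ring $\widehat\cO_{X,x}$. By Theorem A, in dimension $d\geq3$ the homeomorphism type of $\RZ(X,x)$ therefore determines that of $\NL(X,x)$.

For $d\geq3$ and $m\geq1$, consider the cone
\[X_m=\{z_0^m+\dots+z_d^m=0\}\subset\bA^{d+1}_{\overline\bQ}.\]
It is normal, and the blowing-up of the origin is a good resolution whose dual complex is a point. By Theorem B, all the links $\NL(X_m,0)$ are homeomorphic to $\NL(\bA^d_{\overline\bQ},0)$. On the other hand, $\widehat\cO_{X_m,0}$ has multiplicity $m$. By Theorem A, no two of the spaces $\RZ(X_m,0)$ are homeomorphic.
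\end{example}

\begin{thebibliography}{KLOS}

\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[BPS]{BPS} F. Bogomolov, A. Pirutka and A. Silberstein, \emph{Families of disjoint divisors on varieties}, Eur. J. Math. \textbf{2} (2016); arXiv:1504.05534.

\bibitem[BT]{BT} F. Bogomolov and Yu. Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. \textbf{18} (2008), 400--462.

\bibitem[CO]{CO} B. Castle and R. O'Gorman, \emph{Topological reconstruction theorems over uncountable algebraically closed fields}, arXiv:2607.14472.

\bibitem[DP]{DP} C. De Concini and C. Procesi, \emph{Complete symmetric varieties II}, Adv. Stud. Pure Math. \textbf{6} (1985), 481--513.

\bibitem[dF]{dF} A. B. de Felipe, \emph{Topology of spaces of valuations and geometry of singularities}, Trans. Amer. Math. Soc. \textbf{371} (2019); arXiv:1711.03909.

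\bibitem[Fa]{Fa} L. Fantini, \emph{Normalized Berkovich spaces and surface singularities}, Trans. Amer. Math. Soc. \textbf{370} (2018); arXiv:1412.4676.

\bibitem[FFR]{FFR} L. Fantini, C. Favre and M. Ruggiero, \emph{Links of sandwiched surface singularities and self-similarity}, Manuscripta Math. \textbf{162} (2020); arXiv:1802.08594.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem[HLP]{HLP} E. Hrushovski, F. Loeser and B. Poonen, \emph{Berkovich spaces embed in Euclidean spaces}, Enseign. Math. \textbf{60} (2014); arXiv:1210.6485.

\bibitem[JM]{JM} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

\bibitem[KLOS]{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \emph{What determines an algebraic variety?}, Ann. of Math. Stud. 216, Princeton Univ. Press, 2023.

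\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KK]{KK} W. Kubi\'s and A. Kwiatkowska, \emph{The Lelek fan and the Poulsen simplex as Fra\"iss\'e limits}, arXiv:1512.09252.

\bibitem[Mi]{Mi} J. Mioduszewski, \emph{Mappings of inverse limits}, Colloq. Math. \textbf{10} (1963), 39--44.

\bibitem[Pa]{Pa} C. D. Papakyriakopoulos, \emph{A new proof of the invariance of the homology groups of a complex}, Bull. Soc. Math. Gr\`ece \textbf{22} (1943), 1--154.

\bibitem[Po]{Po} B. Poizat, \emph{Stable groups}, Math. Surveys Monogr. 87, Amer. Math. Soc., 2001.

\bibitem[RS]{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Th]{Th} A. Thuillier, \emph{G\'eom\'etrie toro\"idale et g\'eom\'etrie analytique non archim\'edienne}, Manuscripta Math. \textbf{123} (2007), 381--451.

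\bibitem[ZS]{ZS} O. Zariski and P. Samuel, \emph{Commutative algebra}, Vol. II, Van Nostrand, 1960.

\end{thebibliography}

\end{document}
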